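# Supercuspidal representations above a generic character, for every residue field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fintzen and Schwein construct supercuspidal representations from Yu's data without the genericity condition (GE2), provided the residue field has more than two elements. Takaya treats all residue fields but assumes (GE2). We remove both hypotheses at once. We also replace the depth-zero part of the datum by an arbitrary supercuspidal representation of smaller depth, and we determine exactly which representations are obtained. The main step is a Hecke algebra isomorphism, valid for every $p$, that parametrizes all irreducible representations containing a given generic minimal $K$-type.

## 1. Introduction

Let $F$ be a nonarchimedean local field with integers $\mathcal O$, maximal ideal $\mathfrak p$, and residue field of order $q$ and characteristic $p$. Fix a character $\Lambda$ of $F$ that is trivial on $\mathfrak p$ but not on $\mathcal O$. Let $\mathbf G$ be a connected reductive $F$-group that splits over a tame extension. We write $G=\mathbf G(F)$, and similarly for other groups. Representations are smooth and complex. $G_x$ denotes the stabilizer of a point $x$ of the reduced building.

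### 1.1. The input

Let $\mathbf H\subseteq\mathbf G$ be a twisted Levi subgroup that splits over a tame extension, with maximal central torus $\mathbf Z$. Write $\mathfrak g=\mathfrak h\oplus\mathfrak n$, where $\mathfrak n$ is the sum of the nonzero $\mathbf Z$-weight spaces. Let $r>0$ and $s=r/2$. For a cocharacter $\lambda$, write $d\lambda$ for $d\lambda(1)$.

An $\mathbf H$-invariant $X\in\mathfrak h^*$ is *generic of depth $-r$* if, for a maximal torus $\mathbf T\subseteq\mathbf H$,
$$\operatorname{val}X(d\lambda)\ge -r\quad(\lambda\in X_*(\mathbf T)),\qquad \operatorname{val}X(d\alpha^\vee)=-r\quad(\alpha\in\Phi(\mathbf G,\mathbf T)\smallsetminus\Phi(\mathbf H,\mathbf T)).$$
For $\mathbf H\ne\mathbf G$ these are the conditions (GE0) and (GE1) of [FS]. Write $X\equiv X'$ if $\operatorname{val}(X-X')(d\lambda)>-r$ for all $\lambda$. Yu's condition (GE2) says that the stabilizer of the class of $X|_{\mathfrak t}$ in the Weyl group of $\mathbf G$ is the Weyl group of $\mathbf H$. We do not assume it. Put
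$$N=\{g\in G:\ {}^g\mathbf H=\mathbf H,\ {}^gX\equiv X\}.$$
The group $N/H$ embeds in that stabilizer modulo the Weyl group of $\mathbf H$. So it is finite, and it is trivial under (GE2).

Let $\mathcal B$ be the image of the building of $H$ in the reduced building of $G$. For $y\in\mathcal B$ we have Yu's groups
$$J_y=(H,G)_{y,r,s}\ \supseteq\ J_y^+=(H,G)_{y,r,s+}\ \supseteq\ G_{y,r}.$$
They correspond to the lattices $\mathfrak h_{y,r}\oplus\mathfrak n_{y,s}$ and $\mathfrak j_y^+=\mathfrak h_{y,r}\oplus\mathfrak n_{y,s+}$. Through the Moy–Prasad isomorphism, $\Lambda\circ X$ defines a character $\hat\psi_y$ of $J_y^+/G_{y,r+}$. Let $\psi_y$ be its restriction to $H_{y,r}$. A character $\phi$ of $H$ is *generic of depth $r$* if $\phi|_{H_{x,r}}=\psi_x$ for some generic $X$ and some $x\in\mathcal B$.

A *tower* consists of:

- tame twisted Levi subgroups $\mathbf G=\mathbf G_1\supseteq\mathbf G_2\supsetneq\dots\supsetneq\mathbf G_{n+1}$, with $n\ge1$ and $\mathbf G_{n+1}$ elliptic (its centre is anisotropic modulo that of $\mathbf G$);
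- real numbers $r_1>\dots>r_n>0$;
- characters $\phi_i$ of $G_{i+1}$ that are generic of depth $r_i$ relative to $\mathbf G_i$.

A datum of [FS] with $n\geq 1$ gives a tower together with a depth-zero supercuspidal representation $\text{c-ind}\,\rho$ of $G_{n+1}$. We call the representation of $G_{n+1}$ the *seed*.

### 1.2. Previous results

- Yu [Y] (see also [Fi], [FKS]) constructs supercuspidal representations for $p$ odd, under (GE2), from depth-zero seeds.
- Fintzen and Schwein [FS] drop (GE2) and allow $p=2$. They use depth-zero seeds and need $q>2$; their own argument needs $q>3$.
- Takaya [T] allows every $q$, under (GE2). His induction step applies to any irreducible seed $\text{c-ind}_{H_x}^H\tau$ with $\tau$ trivial on $H_{x,r}$. He raises the question of what happens without (GE2).
- Liu, Nie and Yu [LNY] construct supercuspidal representations geometrically, for every $q$, from characters of unramified elliptic tori. They prove irreducibility when the character has trivial stabilizer. Their characters need not come from towers, so neither their result nor ours contains the other.
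- Hecke algebra isomorphisms of the kind proved here go back to Howe and Moy [HM] for $\mathrm{GL}_n$. For general tame groups, reductions to depth zero are proved in [AFMO] and [DF], for odd $p$ and with (GE2) in force.

The case left open by [FS] and [T] is substantial. If $p=2$ and $-1$ lies in the Weyl group, then (GE2) fails for every $\mathbf H\ne\mathbf G$, because $-X\equiv X$. So for $\mathrm{Sp}_{2m}$, $G_2$, $F_4$, $E_7$ and $E_8$ over $\mathbb Q_2$, neither theorem applies to any tower with $\mathbf G_{n+1}\neq\mathbf G$.

### 1.3. New results

There is no hypothesis on $p$, $q$ or $\operatorname{char}F$ below. A representation of a central extension by $\mathbb C^\times$ is *genuine* if each $c\in\mathbb C^\times$ acts by $c$.

**Theorem A.** *Let $\mathbf H\ne\mathbf G$ and let $X$ be generic of depth $-r$. There is a central extension $1\to\mathbb C^\times\to\tilde N\to N\to1$, with a splitting over $H$, such that the following hold.*

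*(a) Let $\eta_y$ be the irreducible representation of $J_y$ containing $\hat\psi_y$. There are support-preserving algebra isomorphisms*
$$\operatorname{End}_{\tilde N}\big(\text{c-ind}_{\mathbb C^\times H_{y,r}}^{\tilde N}\psi_y\big)\cong\operatorname{End}_G\big(\text{c-ind}_{J_y}^G\eta_y\big)\qquad(y\in\mathcal B).$$

*(b) They combine to give a bijection $\Theta$ from the irreducible genuine representations of $\tilde N$ containing some $\psi_y$ onto the irreducible representations of $G$ containing some $\hat\psi_y|_{G_{y,r}}$.*

*(c) If $\mathbf H$ is elliptic, then $\Theta(W)$ is supercuspidal if and only if $W|_H$ is.*

For a tower, let $J^+_{i,y}$ and $\hat\psi_{i,y}$ be the objects attached to $(\mathbf G_i,\mathbf G_{i+1},\phi_i)$. Let $y$ be a point of the building of $G_{n+1}$. A *$\theta$-vector at $y$* is a nonzero vector on which each $J^+_{i,y}$ acts by $\phi_1\cdots\phi_{i-1}\hat\psi_{i,y}$. It has *depth zero* if moreover $(G_{n+1})_{y,0+}$ acts on it by $\phi_1\cdots\phi_n$.

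**Theorem B.** *Fix a tower. Every irreducible supercuspidal representation $\pi_0$ of $G_{n+1}$ of depth less than $r_n$ gives rise to a finite nonempty set $\Pi(\pi_0)$ of irreducible supercuspidal representations of $G$, with the following properties.*

1. *The union of the sets $\Pi(\pi_0)$ consists exactly of the irreducible supercuspidal representations having a $\theta$-vector. The depth-zero seeds give exactly those having a $\theta$-vector of depth zero.*
2. *If all $\phi_i$ satisfy (GE2), then $\Pi(\pi_0)$ is a singleton and determines $\pi_0$.*
3. *Suppose $\pi_0=\text{c-ind}_{(G_{n+1})_x}^{G_{n+1}}\tau$ with $\tau$ trivial on $(G_{n+1})_{x,r_n}$. Suppose also that $\tau$ is rigid (§6) or that all $\phi_i$ satisfy (GE2). Then every member of $\Pi(\pi_0)$ is compactly induced from an irreducible representation of $G_x$.*

The depth-zero types $\rho$ of [FS] are rigid, and so are the epipelagic types of Reeder and Yu [RY] (Lemma 6.2). Thus **every datum of [FS] gives rise to compactly induced irreducible supercuspidal representations, including when $q=2$**. The representations constructed in [Y] and [FS] have depth-zero $\theta$-vectors by construction, so they all occur among ours.

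Three things are new: the case $q=2$ without (GE2); arbitrary supercuspidal seeds, which need not be known to be compactly induced; and the classification in Theorems A and B(1) for every $p$. The map $\Theta$ depends on choices made in §4, and we do not determine whether $\tilde N$ splits over $N$.

**Example.** Take $\mathbf G=\mathrm{Sp}_{2m}$ over $\mathbb Q_2$ and $\mathbf H=\mathrm U_1\times\mathrm{Sp}_{2m-2}$, with $\mathrm U_1$ unramified. The coroots outside $\mathbf H$ pair to $\pm1$ with a generator of $X^*(\mathrm U_1)$. So every character of $\mathrm U_1(F)$ of depth $r\ge1$ is generic, and none satisfies (GE2). Theorem B applies to every irreducible supercuspidal representation of $\mathrm{Sp}_{2m-2}(\mathbb Q_2)$ of depth less than $r$.

### 1.4. Method and credit

We realize all the $\eta_y$ inside one representation of a Heisenberg group over $F$, using the lattice models of [MVW]. This normalizes all intertwining operators at once. The Hecke algebra computation then reduces to pairs of nearby points of $\mathcal B$.

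The symplectic $F$-space $\mathfrak g/\mathfrak h$ also appears, for odd $p$, in [FK]. Families of Heisenberg representations over the building appear in [DF]. The decomposition into linear and unitary pieces follows [G], [FKS] and [T]. Section 3 adapts arguments of Adler [A] and Yu. From [FS] we take the use of self-duality when $p=2$ and the passage to the simply connected cover.

## 2. Preliminaries

In §§2–6 we fix $\mathbf H\neq\mathbf G$ and $X$. The set $\mathcal B$ is convex, and it is stable under the $F$-automorphisms of $\mathbf G$ that preserve $\mathbf H$. If $\mathbf H$ is elliptic, $\mathcal B$ is the reduced building of $H$.

Fix a finite tame Galois extension $E/F$ with group $\Gamma$. We take it so large that any two points of $\mathcal B$ lie in the apartment of an $E$-split maximal $F$-torus $\mathbf T$ of $\mathbf H$, and likewise for $\mathbf G$. We use the following standard facts ([Y, §§1–2], [A, §1], [KP, Ch. 13]).

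**(F1)** The filtration lattices and the positive-depth filtration groups over $F$ are the $\Gamma$-invariants of those over $E$. The Moy–Prasad isomorphisms for $G_{y,t}/G_{y,t+}$ ($t>0$) and $G_{y,s+}/G_{y,r+}$ are canonical. Over $E$ they send a root element $u_\alpha(c)$ to $du_\alpha(c)$, and $\lambda(1+c)$ to $c\,d\lambda$. On graded pieces they turn commutators into brackets and $\operatorname{Ad}-1$ into $\operatorname{ad}$.

**(F2)** For points in the apartment of $\mathbf T$, each of $J_y(E)$, $J_y^+(E)$, $\mathbf H(E)_{y,t}$, $\mathbf G(E)_{y,t}$ ($t>0$) is the product, in any order, of its intersections with $\mathbf T(E)$ and the root groups. The same holds for finite intersections of these groups.

**(F3)** Some element of $\mathcal O_E$ has trace $1$. So $H^1(\Gamma,\cdot)$ vanishes on $\mathcal O_E$-modules with semilinear action. By successive approximation it vanishes on all the groups in (F2). Hence $(K_1K_2)^\Gamma=K_1^\Gamma K_2^\Gamma$ for any two of these groups.

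By invariance, $X$ vanishes on all root spaces, and on $d\alpha^\vee$ for the roots $\alpha$ of $\mathbf H$. So $X\in\mathfrak h^*_{y,-r}$ for every $y\in\mathcal B$. For invariant $X'$, the relation $X\equiv X'$ means $X-X'\in\mathfrak h^*_{y,(-r)+}$. In particular $g\in N$ carries $(J_y^+,\hat\psi_y)$ to $(J^+_{gy},\hat\psi_{gy})$.

Put $\langle v,v'\rangle=X([v,v'])$ on $\mathfrak n$. Root by root, genericity gives
$$v\mapsto\langle v,\cdot\rangle\ \text{ maps }\ \mathfrak n_{y,t}\ \text{ bijectively onto }\ \mathfrak n^*_{y,t-r}.\tag{2.1}$$
This holds over $E$, and hence over $F$. In particular $\mathfrak n_{y,s}$ and $\mathfrak n_{y,s+}$ are each other's annihilators modulo $\mathfrak p$.

Write $y\preceq w$ if $J_y(E)\subseteq J_w(E)$. In that case $H_{y,r}\subseteq H_{w,r}$. By duality we also have, over $E$ and over $F$,
$$\mathfrak n_{w,s+}\subseteq\mathfrak n_{y,s+}\subseteq\mathfrak n_{y,s}\subseteq\mathfrak n_{w,s}.\tag{2.2}$$
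The filtration jumps at $w$ are discrete, so $y\preceq w$ for all $y$ near $w$. Along a segment, $J_y(E)$ changes at only finitely many points. Hence every segment can be subdivided so that consecutive points are comparable for $\preceq$.

**Lemma 2.1.** *Let $y,z,w\in\mathcal B$.*

*(a) $J_zJ_y\cap N=H_{z,r}H_{y,r}$.*

*(b) If $w\in[y,z]$, then $H_{w,r}=(H_{w,r}\cap H_{z,r})(H_{w,r}\cap H_{y,r})$.*

*(c) If $y\preceq w$, then $J_w^+=H_{w,r}(J_w^+\cap J_y^+)$.*

*Proof.* By (F3) it suffices to find the factorizations over $E$. Part (c) follows from (F2) and (2.2).

For the rest, choose $\mathbf T\subseteq\mathbf H$ whose apartment contains $y$ and $z$. Choose opposite Borel subgroups $\mathbf B^\pm=\mathbf T\mathbf U^\pm$ of $\mathbf G_E$ with $\alpha(z-y)\ge0$ for all positive $\alpha$. As the point moves from $y$ to $z$, the positive root filtration groups grow and the negative ones shrink. With (F2) this proves (b), and it gives
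$$J_z(E)J_y(E)=(J_z(E)\cap\mathbf U^+)\ \mathbf T(E)_r\ (J_y(E)\cap\mathbf U^-).$$

Let $g$ lie in this set and normalize $\mathbf H$. By conjugacy of maximal tori and the Bruhat decomposition of $\mathbf H$, we have $g\in(\mathbf B^+\cap\mathbf H)\dot w(\mathbf B^-\cap\mathbf H)$ for some $\dot w$ normalizing $\mathbf T$. Since $g\in\mathbf B^+\mathbf B^-$, we get $\dot w\in\mathbf T$. By uniqueness of coordinates in the big cell, the three factors of $g$ lie in $\mathbf H$. This proves (a). ∎

## 3. Intertwining

**Lemma 3.1** (cf. [Y, Lemma 8.6]). *Let $t>0$. Every element of $X+\mathfrak h^*_{y,(-r)+}+\mathfrak n^*_{y,t-r}$ is $G_{y,t}$-conjugate to an element of $X+\mathfrak h^*_{y,(-r)+}$. Consequently, a representation of $G$ that contains $\hat\psi_y|_{G_{y,r}}$ contains $\hat\psi_y$.*

*Proof.* By (2.1), the $\mathfrak n^*$-component of the element is $-\operatorname{ad}^*(v)X$ for some $v\in\mathfrak n_{y,t}$. Conjugating by an element of $G_{y,t}$ that corresponds to $v$ replaces $t$ by $t+$. Iterate and pass to the limit.

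For the second claim, choose a character of the abelian group $G_{y,s+}/G_{y,r+}$ that occurs in the representation and extends $\hat\psi_y|_{G_{y,r}}$. It is represented by an element of $X+\mathfrak g^*_{y,(-r)+}$. A conjugate of it is represented by an element of $X+\mathfrak h^*_{y,(-r)+}$, and this conjugate restricts to $\hat\psi_y$ on $J_y^+$. ∎

Let $(\mathbf H',X')$ be a second pair with the same $r$. We use primes for the objects attached to it, and enlarge $E$ if necessary.

**Lemma 3.2.** *If $X+\mathfrak h^*_{y,(-r)+}$ meets $X'+\mathfrak h'^*_{y',(-r)+}$ in $\mathfrak g^*$, then $\mathbf H=\mathbf H'$ and $X\equiv X'$.*

*Proof.* Let $Y$ be a common element. We first work over $\bar F$.

The spaces $\mathfrak h$ and $\mathfrak n$ are orthogonal for the form $Y([\cdot,\cdot])$. The form is nondegenerate on $\mathfrak n$, since it agrees with $\langle\cdot,\cdot\rangle$ on graded pieces. So its radical lies in $\mathfrak h$.

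Let $\mathbf C$ be the reduced identity component of the stabilizer of $Y$. Then $\operatorname{Lie}\mathbf C\subseteq\mathfrak h$, and $\mathbf C$ contains $\mathbf Z$ and $\mathbf Z'$. The torus $\mathbf Z$ acts trivially on $\operatorname{Lie}\mathbf C$, so it is central in $\mathbf C$. Thus $\mathbf Z\mathbf Z'$ is a torus fixing $Y$. Its centralizer $\mathbf L=\mathbf H\cap\mathbf H'$ is a Levi subgroup.

We claim that $Y$ vanishes on the Lie algebra of the unipotent radical of some Borel subgroup of $\mathbf L$ (an argument from [KW]). We may pull $Y$ back to the simply connected cover of $\mathbf L^{\rm der}$. There every $d\alpha^\vee$ is nonzero, so some $Y_0\in\mathfrak t^*$ is nonzero on all of them. The conjugation map on $\mathfrak t^*$ then has surjective differential at $(1,Y_0)$. So the conjugates of the annihilator of a fixed nilradical form a dense set. This set is closed because the flag variety is complete. The claim follows.

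Let $\mathbf T$ be a maximal torus of this Borel subgroup of $\mathbf L$. Extend the latter to a Borel subgroup $\mathbf T\mathbf U$ of $\mathbf H$. Since $Y$ kills the root spaces outside $\mathbf L$, it kills $\operatorname{Lie}\mathbf U$. So does $X$.

Take a finite extension $E'/E$ over which $\mathbf T$ and $\mathbf U$ are defined and $\mathbf T$ splits. As $\mathbf H_E$ is split, $Y-X\in\mathfrak h^*(E')_{y,(-r)+}$. By the Iwasawa decomposition, $y=uy_0$ with $u\in\mathbf U(E')$ and $y_0$ in the apartment of $\mathbf T$. For $\lambda\in X_*(\mathbf T)$, the vector $\operatorname{Ad}(u)d\lambda$ lies both in $\mathfrak h(E')_{y,0}$ and in $d\lambda+\operatorname{Lie}\mathbf U$. Hence $\operatorname{val}(Y-X)(d\lambda)>-r$.

The same holds for $X'$, with the same $\mathbf T$. So $\operatorname{val}(X-X')(d\lambda)>-r$ for all $\lambda$. The roots of $\mathbf H$ are exactly those with $\operatorname{val}X(d\alpha^\vee)>-r$, and similarly for $\mathbf H'$. Thus $\mathbf H=\mathbf H'$. ∎

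**Proposition 3.3.** *If $\hat\psi_y$ and $\hat\psi'_{y'}$ agree on $J_y^+\cap J'^+_{y'}$, then there are $j\in J_y$ and $j'\in J'_{y'}$ with ${}^j\mathbf H={}^{j'}\mathbf H'$ and ${}^jX\equiv{}^{j'}X'$. In particular, if $g\in G$ and $\hat\psi_z$ agrees with ${}^g\hat\psi_y$ on their common domain, then $g\in J_zNJ_y$.*

*Proof.* Let $v\in\mathfrak j_y^+\cap\mathfrak j'^+_{y'}$. Use root coordinates in an apartment of $\mathbf G$ containing $y$ and $y'$. By (F1), some element of $\mathbf G(E)_{y,s+}\cap\mathbf G(E)_{y',s+}$ corresponds to $v$ under both Moy–Prasad isomorphisms. Such elements form a $\Gamma$-stable coset of $\mathbf G(E)_{y,r+}\cap\mathbf G(E)_{y',r+}$. By (F3) one of them is rational, and it lies in $J_y^+\cap J'^+_{y'}$. Thus $\Lambda((X-X')(v))=1$.

So $X-X'$ lies in the sum of the annihilators of the two lattices. That is, $X+\mathfrak h^*_{y,(-r)+}+\mathfrak n^*_{y,-s}$ meets its primed analogue. Apply Lemma 3.1 with $t=s$ to a common element, once for each pair. We have $G_{y,s}=J_yH_{y,s}$, and $H_{y,s}$ preserves $X+\mathfrak h^*_{y,(-r)+}$. So the conjugating elements can be taken in $J_y$ and $J'_{y'}$. Now apply Lemma 3.2. ∎

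## 4. One model for all the Heisenberg representations

### 4.1. The Heisenberg group over $F$

For each weight $\beta$ of $\mathbf Z$ on $\mathfrak n(E)$, choose $c_\beta\in\mathcal O_E$ such that
$$c_{\gamma\beta}=\gamma(c_\beta)\quad(\gamma\in\Gamma),\qquad c_\beta+c_{-\beta}=1.$$
For odd $p$ take $c_\beta=1/2$. For $p=2$ and $-\beta\notin\Gamma\beta$, take $1$ on $\Gamma\beta$ and $0$ on $-\Gamma\beta$. For $p=2$ and $-\beta\in\Gamma\beta$, let $F_\beta\supset F_{\pm\beta}$ be the fields of definition of $\beta$ and $\{\pm\beta\}$. This quadratic extension is tame, and we take an integer $c_\beta\in F_\beta$ of trace $1$.

Put $b(v,v')=\sum_\beta c_\beta\langle v_\beta,v'_{-\beta}\rangle$. This form is $F$-rational and $H$-invariant. It satisfies
$$b(v,v')-b(v',v)=\langle v,v'\rangle,\qquad \operatorname{val}b(\mathfrak n_{y,t},\mathfrak n_{y,t'})\ge t+t'-r.$$
Let $P=\mathfrak n\times F$, with product $(v,c)(v',c')=(v+v',c+c'+b(v,v'))$. The group $H$ acts on $P$ through $\mathfrak n$. Put
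$$P_y=\mathfrak n_{y,s}\times\mathcal O,\qquad P_y^+=\mathfrak n_{y,s+}\times\mathfrak p,\qquad \bar P_y=P_y/P_y^+.$$
The cosets of $P_y^+$ in $P_y$ are additive cosets, so (F3) applies to them.

By (2.1), the finite group $\bar P_y$ has a unique irreducible representation with central character $\Lambda$. Also by (2.1), $P/P_yF$ permutes simply transitively the characters of $P_y^+F$ that extend $\Lambda$. So every representation of $P$ with central character $\Lambda$ is compactly induced from the action of $P_yF$ on its $P_y^+$-invariants.

It follows that all such representations are multiples of one irreducible representation $(\eta,\mathcal S)$. Moreover $\mathcal S_y:=\mathcal S^{P_y^+}$ is irreducible under $\bar P_y$, and $\mathcal S=\text{c-ind}_{P_yF}^P\mathcal S_y$.

Let $\varepsilon_y:\mathcal S\to\mathcal S_y$ be the averaging projector, and put
$$R_{zy}=\varepsilon_z|_{\mathcal S_y}:\mathcal S_y\to\mathcal S_z.$$
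If $y\preceq w$, then $\mathcal S_y\subseteq\mathcal S_w$ by (2.2), and so $R_{zw}R_{wy}=R_{zy}$.

**Lemma 4.1.** *$R_{zy}$ is nonzero and spans $\operatorname{Hom}_{P_y\cap P_z}(\mathcal S_y,\mathcal S_z)$.*

*Proof.* By Mackey's formula this space embeds in $\operatorname{End}_P(\mathcal S)=\mathbb C$. Next consider $\text{c-ind}_{P_y^+F}^P\Lambda$, a multiple of $\mathcal S$. Its basic function, supported on $P_y^+F$, is fixed by $P_y^+$. The average of this function over $P_z^+$ is nonzero at $1$, because $P_z^+\cap P_y^+F\subseteq P_y^+$. Hence $\varepsilon_z\varepsilon_y\ne0$. ∎

**Lemma 4.2.** *There are homomorphisms $\iota_y:J_y\to\bar P_y$, compatible with the action of $H$, such that:*

*(a) $\eta_y:=\eta\circ\iota_y$, acting on $\mathcal S_y$, is the unique irreducible representation of $J_y$ containing $\hat\psi_y$;*

*(b) $\hat\psi_y=\hat\psi_z$ on $J_y^+\cap J_z^+$, and $\operatorname{Hom}_{J_y\cap J_z}(\mathcal S_y,\mathcal S_z)=\mathbb C R_{zy}$.*

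*Proof.* Let $k_E$ be the residue field of $E$. The functional $X$ defines a surjection $\bar X:J_y^+(E)\to k_E$. Both $J_y(E)/\ker\bar X$ and $\bar P_y(E)$ are central extensions of $\mathsf V=\mathfrak n(E)_{y,s}/\mathfrak n(E)_{y,s+}$ by $k_E$. By (F1) they have the same commutator pairing.

Choose $\mathbf T\subseteq\mathbf H$ whose apartment contains $y$. Then $\mathsf V$ is a direct sum of root lines. Each extension has a given splitting over each line, by $u_\alpha(c)$ and by $(du_\alpha(c),0)$ respectively. So there is a unique isomorphism of extensions that matches these splittings. Call it $\iota_y$. It is $\Gamma$-equivariant by uniqueness.

Fix opposite parabolic subgroups of $\mathbf G_E$ with Levi factor $\mathbf H_E$. The form $b$ vanishes on the Lie algebra of each unipotent radical. So $\iota_y$ maps the intersection of $J_y(E)$ with each radical into $\mathsf V\times\{0\}$. This property characterizes $\iota_y$ without reference to $\mathbf T$. Hence $\iota_y$ is independent of $\mathbf T$ and compatible with $H$.

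Take $\Gamma$-invariants. By (F3), $\iota_y$ induces $J_y/J_y^+\cong\mathfrak n_{y,s}/\mathfrak n_{y,s+}$. Also $\Lambda\circ\iota_y=\hat\psi_y$ on $J_y^+$. The commutator pairing is nondegenerate, so (a) follows.

For (b), let the apartment contain both $y$ and $z$. Checking on the generators in (F2), we see that $\iota_y$ and $\iota_z$ are induced by a single $\Gamma$-equivariant homomorphism
$$(J_y\cap J_z)(E)\longrightarrow(P_y\cap P_z)(E)/(P_y^+\cap P_z^+)(E).$$
Modulo $k_E$ it is surjective, with kernel $(J_y^+\cap J_z^+)(E)$. By (F3), it gives a homomorphism $J_y\cap J_z\to(P_y\cap P_z)/(P_y^+\cap P_z^+)$ that is surjective modulo $\mathcal O/\mathfrak p$. Its existence gives the first claim. Its surjectivity and Lemma 4.1 give the second. ∎

### 4.2. The Weil representation of $H$

We use one external result. Over a local field of characteristic not $2$, consider the symplectic space underlying a skew-Hermitian space over a quadratic field extension. Its Heisenberg representation extends to a smooth representation of the semidirect product with the unitary group ([MVW, Ch. 3], [K]). We need this only for odd $p$.

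**Proposition 4.3.** *There is a homomorphism $\omega:H\to\mathrm{GL}(\mathcal S)$ such that $\omega(h)\eta(u)\omega(h)^{-1}=\eta(hu)$ for all $u\in P$, and such that $H_{y,0+}$ acts trivially on $\mathcal S_y$ for every $y\in\mathcal B$.*

*Proof.* Decompose $\mathfrak n$ according to the orbits of $\Gamma\times\{\pm1\}$ on the weights of $\mathbf Z$. The decomposition is $b$-orthogonal and compatible with $H$ and with all the lattices. So $\mathcal S$ and $\mathcal S_y$ decompose as tensor products, and we may treat the orbit of a single weight $\beta$.

Let $\hat H$ be the group of pairs $(h,\Omega)\in H\times\mathrm{GL}(\mathcal S)$ with $\Omega\eta(u)\Omega^{-1}=\eta(hu)$. It is a central extension of $H$ by $\mathbb C^\times$. The group $H_{y,0+}$ acts trivially on $\bar P_y$. By Schur's lemma it has a unique lift $H_y^\dagger\subset\hat H$ acting trivially on $\mathcal S_y$. We need a splitting of $\hat H$ that contains every $H_y^\dagger$.

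*The case $-\beta\notin\Gamma\beta$.* Here $\mathfrak n=\mathfrak n^+\oplus\mathfrak n^-$, where both summands are $H$-stable and $b$ vanishes on each. Use the Schrödinger model $\mathcal S=\text{c-ind}_{\mathfrak n^+\times F}^P\Lambda$ and put $(\omega(h)f)(u)=f(h^{-1}u)$. Evaluation at $1$ is $H$-invariant and nonzero on $\mathcal S_y$. So the scalars by which $H_{y,0+}$ acts on $\mathcal S_y$ equal $1$.

*The case $-\beta\in\Gamma\beta$.* Let $c\in F_\beta$ act on the weight space of $\gamma\beta$ by $\gamma(c)$. This action is $F$-rational and commutes with $H$. It satisfies $b(cv,v')=b(v,\bar cv')$, where the bar is the conjugation of $F_\beta/F_{\pm\beta}$. So $\langle\cdot,\cdot\rangle$ is the trace of a skew-Hermitian form, and $H$ acts through its unitary group.

Let $\mathcal D\subseteq\mathbb Z$ be the subgroup of those $d$ for which some character of $\hat H$ is $c\mapsto c^d$ on scalars and is trivial on every $H_y^\dagger$. If $1\in\mathcal D$, the kernel of the corresponding character is the required splitting.

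*Step 1: a source of characters.* Suppose we are given lines $\ell_y$ ($y\in\mathcal B$) and transitive isomorphisms $\ell_y\cong\ell_w$ for $y\preceq w$. Suppose $\hat H$ acts compatibly by maps $\ell_y\to\ell_{hy}$, with scalars acting by $c^d$ and $H_y^\dagger$ acting trivially on $\ell_y$.

The sets $\{y:y\preceq w\}$ are open, so the lines form a local system on the contractible space $\mathcal B$. Its global sections form a line. The action of $\hat H$ on this line shows that $d\in\mathcal D$.

*Step 2: $\mathcal D$ contains a prime $m\ne p$, and $m=2$ if $p$ is odd.* Choose a group $A$ of norm-one elements of $F_\beta$ of prime order $m\neq p$. For odd $p$ take $A=\{\pm1\}$. For $p=2$ the extension $F_\beta/F_{\pm\beta}$ is unramified, and we take $m$ dividing $q'+1$, where $q'$ is the order of the residue field of $F_{\pm\beta}$.

The group $A$ acts on $P$, preserving every $P_y$ and $P_y^+$. For $1\ne a\in A$, the element $a-1$ is a unit. So $A$ acts freely on the nonzero elements, and on the nontrivial characters, of every quotient of the lattices in (2.2). As $A$ is cyclic, its projective action on $\mathcal S$ lifts to a linear action, which we fix.

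Let $1\neq a\in A$. The operators $\eta(v,0)$, for $v\in\mathfrak n_{y,s}/\mathfrak n_{y,s+}$, form a basis of $\operatorname{End}\mathcal S_y$. Conjugation by $a$ permutes this basis with one fixed point. Thus
$$|\operatorname{tr}(a\mid\mathcal S_y)|^2=1.\tag{4.1}$$

Let $y\preceq w$ and $Q=P_y^+/P_w^+$. Then $\mathcal S_w/\mathcal S_y$ is the sum of the eigenspaces for the nontrivial characters of $Q$, and $A$ permutes these freely. So $\operatorname{tr}(a\mid\mathcal S_y)$ is independent of $y$. An element of $\hat H$ commutes with $a$ up to a scalar. Comparing traces shows that this scalar is $1$.

Let $\nu$ be a character of $A$. Choose a $\mu_m$-valued function $f$ on the nontrivial characters of $Q$ with $f(a\xi)=\nu(a)f(\xi)$. Multiplication by $f(\xi)$ on the $\xi$-eigenspace gives an isomorphism of $A$-eigenspaces
$$D_f:(\mathcal S_w/\mathcal S_y)^\nu\to(\mathcal S_w/\mathcal S_y)^{1}.$$
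Changing $f$ changes $\det D_f$ by an $m$-th root of unity. Put
$$\ell_y=\operatorname{Hom}(\det\mathcal S_y^\nu,\ \det\mathcal S_y^{1})^{\otimes m}.$$
Tensoring with $(\det D_f)^{\otimes m}$ gives a canonical, hence $\hat H$-equivariant, isomorphism $\ell_y\cong\ell_w$.

These isomorphisms are transitive. Indeed, let $y'\preceq y\preceq w$. On the characters of $P_{y'}^+/P_w^+$ that are nontrivial on $Q$, use the function chosen for $(y,w)$. On the other nontrivial characters, use the function chosen for $(y',y)$. This is an allowed function for $(y',w)$, and the determinants multiply.

Put $d_\nu=\dim\mathcal S_y^\nu-\dim\mathcal S_y^1$, which is independent of $y$. By Step 1, $md_\nu\in\mathcal D$. Now $\operatorname{tr}(a\mid\mathcal S_y)=\sum_\nu d_\nu\nu(a)$, and by (4.1) this is a unit of $\mathbb Z[\mu_m]$. So the $d_\nu$ have greatest common divisor $1$, and $m\in\mathcal D$.

*Step 3: $p=2$.* Here $\Lambda|_{\mathcal O}$ is real, so $\mathcal S_y$ is self-dual. Let $\ell_y$ be the line of $P_y$-invariant bilinear forms on $\mathcal S_y$. For $y\preceq w$, a nonzero invariant form on $\mathcal S_w$ remains nondegenerate on $\mathcal S_y=\mathcal S_w^Q$. So Step 1 gives $2\in\mathcal D$. As $m$ is odd, $1\in\mathcal D$.

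*Step 4: $p$ odd.* Let $\omega_0$ be the smooth splitting given by the result quoted above. Then $H_{y,0+}$ acts on $\mathcal S_y$ by a character $\chi_y$ of $p$-power order. There are finitely many $H$-orbits of pairs $(H_{y,0+},\mathcal S_y)$, so one power $p^k$ kills all the $\chi_y$.

By Step 2, $2\in\mathcal D$. Composing the corresponding character with $\omega_0$ gives a character $\chi$ of $H$ that equals $\chi_y^2$ on each $H_{y,0+}$. Take $\omega=\omega_0\otimes\chi^{-(p^k+1)/2}$. ∎

## 5. Proof of Theorem A

### 5.1. The extension $\tilde N$

Elements of $N$ need not act on $P$. They do act projectively on the system $(\mathcal S_y,R_{zy})$.

**Lemma 5.1.** *Let $a$ be an $F$-automorphism of $\mathbf G$ with $a\mathbf H=\mathbf H$ and $aX\equiv X$. There is a family of isomorphisms $\omega_y:\mathcal S_y\to\mathcal S_{ay}$ such that*
$$\omega_y\eta_y(j)=\eta_{ay}(a(j))\,\omega_y\quad(j\in J_y),\qquad\omega_zR_{zy}=R_{az,ay}\,\omega_y.$$
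*It is unique up to one common scalar.*

*Proof.* By Lemma 4.2(a), each $\omega_y$ with the first property exists and is unique up to a scalar. By Lemma 4.2(b), $\omega_zR_{zy}=c(z,y)R_{az,ay}\omega_y$ for some $c(z,y)\in\mathbb C^\times$.

If $y\preceq w$, then $R_{zw}R_{wy}=R_{zy}$ gives $c(z,y)=c(z,w)c(w,y)$. Fix $o\in\mathcal B$. Joining $y$ to $o$ by a chain of comparable points shows that $c(z,y)/c(z,o)$ is independent of $z$. Taking $z=y$ gives $c(z,y)=c(z,o)/c(y,o)$. Now replace $\omega_y$ by $c(y,o)^{-1}\omega_y$. Uniqueness holds because $R_{zy}\neq0$. ∎

Let $\tilde N$ be the group of pairs $\tilde g=(g,\omega(\tilde g))$, where $g\in N$ and $\omega(\tilde g)$ is such a family for conjugation by $g$. Embed $\mathbb C^\times$ by $c\mapsto(1,c^{-1})$. Embed $H$ by means of Proposition 4.3. Smoothness of a representation of $\tilde N$ refers to $H$.

Inside $\tilde N$, the group $H_{y,0+}$ consists of the lifts that act trivially on $\mathcal S_y$. Hence
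$$\tilde gh\tilde g^{-1}=\chi_g(h)\cdot ghg^{-1}\qquad(h\in H),\tag{5.1}$$
where $\chi_g$ is a character of $H$ that is trivial on every $H_{y,0+}$.

### 5.2. Two categories

Let $e_y$ and $f_y$ be the idempotents attached to $(J_y^+,\hat\psi_y)$ and $(H_{y,r},\psi_y)$. For a representation $V$ of $G$ put $M_y(V)=\operatorname{Hom}_{J_y}(\mathcal S_y,V)$, so that $e_yV=M_y(V)\otimes\mathcal S_y$. For a genuine representation $W$ of $\tilde N$ put $W_y=f_yW$.

Define linear categories $\mathcal C_G$ and $\mathcal C_N$, both with object set $\mathcal B$. The morphisms from $y$ to $z$ are the natural transformations $M_y(V)\to M_z(V)$ and $W_y\to W_z$ respectively.

The map $e_z:e_yV\to e_zV$ commutes with $J_y\cap J_z$. By Lemma 4.2(b), there is a unique $m_{zy}\in\mathcal C_G(y,z)$ with
$$e_z\,u(\xi)=(m_{zy}u)(\varepsilon_z\xi)\qquad(u\in M_y(V),\ \xi\in\mathcal S_y).\tag{5.2}$$
An element $\tilde g\in\tilde N$ maps $M_y$ to $M_{gy}$ by $\tilde gu=g\circ u\circ\omega(\tilde g)^{-1}$. By Lemma 5.1, $\tilde g\,m_{zy}=m_{gz,gy}\,\tilde g$. Also $m_{yy}=1$, and $H_{y,r}$ acts on $M_y$ by $\psi_y$.

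**Theorem 5.2.** *The formula $\Psi(f_z\tilde gf_y)=m_{z,gy}\,\tilde g$ defines an isomorphism of categories $\Psi:\mathcal C_N\to\mathcal C_G$.*

*Proof. Bijectivity.* The characters $\psi_z$ and $\psi_{gy}$ agree on their common domain. So $f_z\tilde gf_y=f_zf_{gy}\tilde g$ is nonzero. These elements form a basis of $\mathcal C_N(y,z)$ as $g$ runs over $H_{z,r}\backslash N/H_{y,r}$. By the identities preceding the theorem, the two sides of the formula change in the same way when the representative $\tilde g$ changes. Thus $\Psi$ is a well-defined linear map.

By Yoneda's lemma, there is an equality of $J_z\times J_y$-modules
$$e_z\,C_c^\infty(G)\,e_y=\mathcal C_G(y,z)\otimes\operatorname{Hom}(\mathcal S_y,\mathcal S_z).$$
The part supported on $J_zgJ_y$ is generated by $e_zge_y$. By Proposition 3.3 it vanishes unless the double coset meets $N$. For $g\in N$ it is nonzero by Lemma 4.2(b), and
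$$e_zge_y=(m_{z,gy}\,\tilde g)\otimes R_{z,gy}\,\omega(\tilde g).\tag{5.3}$$
Since $\operatorname{Hom}(\mathcal S_y,\mathcal S_z)$ is irreducible, that part equals $\mathbb C\,m_{z,gy}\tilde g\otimes\operatorname{Hom}(\mathcal S_y,\mathcal S_z)$. So the $m_{z,gy}\tilde g$ form a basis of $\mathcal C_G(y,z)$ indexed by $J_z\backslash J_zNJ_y/J_y$. By Lemma 2.1(a), applied to $z$ and $gy$, the two index sets coincide.

*Multiplicativity.* The map $\Psi$ respects composition with elements of $\tilde N$ on either side. By Lemma 2.1(b), $f_zf_y=f_zf_wf_y$ for $w\in[y,z]$. So $\mathcal C_N$ is generated by $\tilde N$ and the morphisms $f_wf_y$ with $w$ and $y$ comparable. It therefore suffices to prove, for such $w,y$ and arbitrary $z$, that
$$\Psi(f_zf_wf_y)=m_{zw}m_{wy}.$$
Let $u\in M_y(V)$. We use that an element of $M_z(V)$ is determined by its value at one nonzero vector.

Suppose $w\preceq y$. Then $f_wf_y=f_y$, so the left side is $m_{zy}$. Choose $\xi\in\mathcal S_w\subseteq\mathcal S_y$ with $\varepsilon_z\xi\ne0$. The inclusion $R_{yw}$ is $J_w$-equivariant, so $e_wu(\xi)=u(\xi)$. Applying $e_z$ and (5.2) gives
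$$(m_{zw}m_{wy}u)(\varepsilon_z\xi)=(m_{zy}u)(\varepsilon_z\xi).$$

Suppose $y\preceq w$. Choose $\xi\in\mathcal S_y\subseteq\mathcal S_w$ with $\varepsilon_z\xi\ne0$. By Lemma 2.1(c), $e_wu(\xi)=f_wu(\xi)$. For $h\in H_{w,r}$ we have $\omega(h)\xi=\xi$, so $h\cdot u(\xi)=(hu)(\xi)$. Hence
$$(m_{zw}m_{wy}u)(\varepsilon_z\xi)=e_zf_wu(\xi)=\int_{H_{w,r}}\psi_w(h)^{-1}\,(m_{z,hy}\,hu)(\varepsilon_z\xi)\,dh.$$
The right side is $(\Psi(f_zf_wf_y)u)(\varepsilon_z\xi)$. ∎

### 5.3. End of the proof

Part (a) is the case $y=z$ of Theorem 5.2.

For (b), recall that $M_y$ is represented by the finitely generated projective representation $\text{c-ind}\,\eta_y$. It gives the usual bijection between irreducible $V$ with $M_y(V)\ne0$ and simple $\mathcal C_G(y,y)$-modules. For such $V$, projectivity shows that $(M_z(V))_z$ is a simple $\mathcal C_G$-module. Conversely, each nonzero component of a simple $\mathcal C_G$-module is simple and determines the module.

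So the irreducible $V$ with some $M_y(V)\ne0$ correspond bijectively to the simple $\mathcal C_G$-modules. By Lemma 3.1, these are the $V$ containing some $\hat\psi_y|_{G_{y,r}}$. The same argument applies to $\tilde N$. Thus $\Psi$ gives the bijection $\Theta$, together with identifications
$$e_y\Theta(W)=W_y\otimes\mathcal S_y.\tag{5.4}$$
In (5.4), $J_y$ acts on the second factor, and $g\in N_y$ acts by $\tilde g\otimes\omega(\tilde g)$.

For (c), choose $y$ with $W_y\ne0$. By admissibility, $\Theta(W)$ is supercuspidal if and only if the function $g\mapsto e_yge_y|_{\Theta(W)}$ has compact support modulo the centre. By (5.3) this support is $J_y\Sigma J_y$, where $\Sigma\subseteq N$ is the support of $g\mapsto f_y\tilde gf_y|_W$. By ellipticity, it does not matter whether we work modulo the centre of $G$ or of $H$.

By Clifford theory and (5.1), $W|_H$ is a finite direct sum of irreducible representations, conjugate to each other up to twists by characters. If $\Sigma$ is compact modulo the centre, then one summand has a nonzero matrix coefficient with compact support modulo the centre. So all summands are supercuspidal. Conversely, if $W|_H$ is supercuspidal, then $\Sigma$ is compact modulo the centre on each of the finitely many cosets of $H$ in $N$. ∎

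## 6. Compact induction

In this section $\mathbf H$ is elliptic and $x\in\mathcal B$. We use the standard criterion: an irreducible representation of an open subgroup that contains the centre and is compact modulo it induces irreducibly if and only if its intertwining is that subgroup.

Let $\tilde\tau$ be an irreducible genuine representation of $\tilde N_x$ on which $H_{x,r}$ acts by $\psi_x$. By Lemma 2.1(a), $N\cap J_x=H_{x,r}$. So the formula
$$\sigma(gj)=\tilde\tau(\tilde g)\otimes\omega(\tilde g)\eta_x(j)\qquad(g\in N_x,\ j\in J_x)$$
defines a representation of $N_xJ_x$. It is irreducible, because $\tilde\tau$ and $\eta_x$ are.

**Proposition 6.1.** *If $W=\text{c-ind}_{\tilde N_x}^{\tilde N}\tilde\tau$ is irreducible, then $\Theta(W)=\text{c-ind}_{N_xJ_x}^G\sigma$.*

*Proof.* Suppose $g$ intertwines $\sigma$. So there is $\Phi\neq0$ with $\Phi\sigma(k)=\sigma(gkg^{-1})\Phi$ wherever both sides are defined. By Proposition 3.3 we may assume $g\in N$. By Lemma 4.2(b), $\Phi=\varphi\otimes R$ with $R=R_{x,gx}\,\omega(\tilde g)$.

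If $k\in N$ fixes $x$ and $g^{-1}x$, then $R\,\omega(\tilde k)=\omega(\tilde g\tilde k\tilde g^{-1})R$ by Lemma 5.1. So $\tilde g$ intertwines $\tilde\tau$ through $\varphi$, and hence $g\in N_x$. Thus $\text{c-ind}\,\sigma$ is irreducible. By (5.4), $\Theta(W)$ contains $\sigma$. Frobenius reciprocity finishes the proof. ∎

To pass from $H$ to $\tilde N$ we must control intertwining by outer automorphisms.

Let $G^\flat$ be the common kernel of the smooth characters of $G$. It contains $H^\flat$ and the unipotent radicals of parabolic subgroups. It also contains the image of $G^{\rm sc}_{y,0+}$, where $\mathbf G^{\rm sc}$ is the simply connected cover of $\mathbf G^{\rm der}$. This last fact is proved in [FS, §4.6], for every $q$, from the Kneser–Tits property and Riehm's theorem on $\mathrm{SL}_1(D)$.

**Definition.** Let $K$ be an open subgroup of finite index in $G_x$. A finite-dimensional representation $\tau$ of $K$ is *rigid* if every $F$-automorphism of $\mathbf G$ that intertwines $\tau|_{K\cap G^\flat}$ fixes $x$.

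Rigidity is preserved by twisting with characters of $G$. By Mackey's formula it is preserved by induction from $K$ to $G_x$. If $K=G_x$ and $\tau$ is rigid, then so is any finite direct sum of such twists of conjugates of $\tau$ by automorphisms fixing $x$.

**Lemma 6.2.** *Let $t\ge0$, and let $\tau$ be a finite-dimensional representation of $G_x/G_{x,t+}$. Suppose $\tau$ has no nonzero vector fixed by $G_{x,t}\cap U$, whenever $\mathbf U$ is the unipotent radical of a proper parabolic subgroup containing a maximal split torus whose apartment contains $x$. Then $\tau$ is rigid.*

*Proof.* Let $a$ be an automorphism with $z=a^{-1}x\neq x$. In an apartment containing $x$ and $z$, let $\mathbf U$ correspond to the roots that are positive on $z-x$. Then $G_{x,t}\cap U\subseteq G_{z,t+}\cap G^\flat$. On this group $\tau\circ a$ is trivial, while $\tau$ has no invariants. So $a$ does not intertwine. ∎

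The hypothesis holds with $t=0$ if $x$ is a vertex and $\tau|_{G_{x,0}}$ is cuspidal. Indeed, $G_{x,0}\cap U$ then maps onto the unipotent radical of a proper parabolic subgroup of the reductive quotient. By the Hilbert–Mumford criterion, it also holds if $t>0$ and $G_{x,t}$ acts through stable functionals in the sense of [RY].

**Proposition 6.3.** *Let $\tau$ be an irreducible representation of $H_x$, rigid for $\mathbf H$, on which $H_{x,r}$ acts by $\psi_x$. Let $W$ be an irreducible genuine representation of $\tilde N$ containing $\tau$. Then $W=\text{c-ind}\,\tilde\tau$ for some $\tilde\tau$ as above, and the associated $\sigma$ is rigid for $\mathbf G$.*

*Proof.* The $\tilde N_x$-span of $\tau$ in $W_x$ is finite-dimensional. Let $\tilde\tau$ be an irreducible subrepresentation of it. By (5.1), $\tilde\tau|_{H_x}$ is a sum of $N_x$-conjugates of $\tau$ twisted by characters of $H$. So it is rigid. By (5.1) again, every element of $\tilde N$ that intertwines $\tilde\tau$ fixes $x$. Hence $\text{c-ind}\,\tilde\tau$ is irreducible and equals $W$.

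Now let an automorphism $a$ of $\mathbf G$ intertwine $\sigma$ on $G^\flat$, through an operator $\Phi\ne0$. Lift $a$ to $\mathbf G^{\rm sc}$. The preimage of $\mathbf H$ and the pull-back $X^{\rm sc}$ of $X$ form a generic pair in $\mathbf G^{\rm sc}$. This pair has the same $\mathcal B$, $\mathfrak n$, $P$ and $\mathcal S$. Its groups $J_y^{\rm sc}$ map into $J_y\cap G^\flat$. By the construction in Lemma 4.2, its representations $\eta_y^{\rm sc}$ are the pull-backs of the $\eta_y$.

So $a$ intertwines $\hat\psi_x^{\rm sc}$. Composing $a$ on either side with conjugation by an element of $J_x^{\rm sc}$ affects neither the hypothesis nor the question whether $ax=x$. By Proposition 3.3 for $\mathbf G^{\rm sc}$, we may therefore assume that $a\mathbf H=\mathbf H$ and $aX^{\rm sc}\equiv X^{\rm sc}$. Lemma 5.1 for $\mathbf G^{\rm sc}$ gives a family $\omega(a)$. Lemma 4.2(b) for $\mathbf G^{\rm sc}$ gives
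$$\Phi=\varphi\otimes R_{x,ax}\,\omega(a).$$

For $h\in H$, the families $\omega(a)\omega(h)\omega(a)^{-1}$ and $\omega(a(h))$ belong to the same automorphism of $\mathbf G^{\rm sc}$. By Lemma 5.1 they differ by a scalar $\chi(h)$. The character $\chi$ is trivial on $H_{x,0+}$, so it is smooth, and hence trivial on $H^\flat$. As in the proof of Proposition 6.1, it follows that $a|_{\mathbf H}$ intertwines $\tilde\tau|_{H_x\cap H^\flat}$ through $\varphi$. Since $\tilde\tau|_{H_x}$ is rigid, $ax=x$. ∎

## 7. Proof of Theorem B

**Lemma 7.1.** *If a character $\phi$ of $H$ restricts to $\psi_x$ for one $x\in\mathcal B$, then it restricts to $\psi_y$ for every $y\in\mathcal B$.*

*Proof.* Choose $\mathbf T\subseteq\mathbf H$ whose apartment contains $x$ and $y$. Let $C_y$ be the image in $H$ of $H^{\rm sc}_{y,r}$, where $\mathbf H^{\rm sc}$ is the simply connected cover of $\mathbf H^{\rm der}$. Each $\mathfrak h_{y,t}$ is the sum of $\mathfrak t_t$ and the image of $\mathfrak h^{\rm sc}_{y,t}$. By (F1) and compactness, $H_{y,r}=T_rC_y$.

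The character $\phi$ is trivial on $C_y\subseteq H^\flat$. So is $\psi_y$, because $X$ kills the image of $\mathfrak h^{\rm sc}$. On $T_r$ we have $\phi=\psi_x=\psi_y$. ∎

**Construction.** Let $\tilde N_i$ and $\Theta_i$ be given by Theorem A for $(\mathbf G_i,\mathbf G_{i+1},\phi_i)$. If $\mathbf G_1=\mathbf G_2$, take $\tilde N_1=\mathbb C^\times\times G$ and let $\Theta_1$ be the identity.

Put $\Pi_{n+1}=\{\pi_0\}$. Suppose $\Pi_{i+1}$ is a finite nonempty set of irreducible supercuspidal representations of $G_{i+1}$ of depth less than $r_i$. Each $\pi\in\Pi_{i+1}$ has nonzero $(G_{i+1})_{y,r_i}$-fixed vectors for some $y$. By Lemma 7.1, $\pi\otimes\phi_i$ then contains $\psi_{i,y}$. So we may define
$$\Pi_i=\{\Theta_i(W):\ W\text{ is irreducible genuine and contains }\pi\otimes\phi_i\text{ for some }\pi\in\Pi_{i+1}\}.$$
This set is finite and nonempty, because $\mathbb C^\times G_{i+1}$ has finite index in $\tilde N_i$. Its members are supercuspidal by Theorem A(c), and they have depth at most $r_i$. So the recursion continues. Put $\Pi(\pi_0)=\Pi_1$.

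**Proof of (1).** Every irreducible representation with a $\theta$-vector has the form $\Theta_1(W)$. In (5.4), the group $(G_2)_{y,0+}$ acts on the factor $W_y$ only. So $\Theta_1(W)$ has a $\theta$-vector at $y$ if and only if some irreducible summand of $W|_{G_2}\otimes\phi_1^{-1}$ has a nonzero vector with two properties:

- it is fixed by $(G_2)_{y,r_1}$;
- it is a $\theta$-vector at $y$ for the tower starting at $\mathbf G_2$.

The same equivalence holds for depth-zero $\theta$-vectors. For $n\ge2$ the first property follows from the second, since $r_1>r_2$. For $n=1$, the existence of such a vector for some $y$ says that the summand has depth less than $r_1$, or depth zero in the second version. Induction on $n$ and Theorem A(c) give (1).

**Proof of (2).** Under (GE2) we have $\tilde N_i=\mathbb C^\times\times G_{i+1}$. Each step is then the injective map $\pi\mapsto\Theta_i(\pi\otimes\phi_i)$.

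**Proof of (3).** Suppose inductively that each $\pi\in\Pi_{i+1}$ is induced from a representation $\tau_{i+1}$ of $(G_{i+1})_x$ that is trivial on $(G_{i+1})_{x,r_i}$. In the rigid case, suppose also that $\tau_{i+1}$ is rigid. If $\mathbf G_i=\mathbf G_{i+1}$, the step is a twist and there is nothing to prove.

Otherwise, let $W$ contain $\pi\otimes\phi_i$. In the rigid case, $W=\text{c-ind}\,\tilde\tau$ by Proposition 6.3 applied to $\tau_{i+1}\otimes\phi_i$. Under (GE2) the same holds with $\tilde\tau=\tau_{i+1}\otimes\phi_i$. By Proposition 6.1, $\Theta_i(W)$ is compactly induced from
$$\tau_i=\operatorname{Ind}_{N_xJ_x}^{(G_i)_x}\sigma.$$
The representation $\tau_i$ is irreducible because its compact induction is. It is trivial on the normal subgroup $(G_i)_{x,r_i+}$. In the rigid case it is rigid, by Proposition 6.3. This completes the induction. ∎
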